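# Representing nonnegativity without denominators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give geometric criteria for every nonnegative function on a two-dimensional real space to be a sum of squares. One criterion covers all real analytic germs. The other covers all irreducible affine surfaces that carry a nonconstant bounded polynomial. Neither restricts the singularities. We obtain complete descriptions of:

- the real analytic germs on which nonnegative functions are sums of squares (two squares then always suffice),
- the irreducible affine surfaces with compact real locus on which nonnegative polynomials are sums of squares,
- the polynomials in two variables whose powers serve as universal denominators in the 17th Hilbert problem.

## Introduction

By the Riesz–Haviland theorem, a linear functional on the polynomials of a real affine variety comes from a measure exactly when it is nonnegative on nonnegative polynomials. Positive definiteness tests the functional on sums of squares only. Solving moment problems by positive definiteness therefore means comparing these two cones.

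Cichoń, Stochel and Szafraniec [6] deduced from their extension criteria that every nonnegative polynomial in $z$ and $\bar z$ is a limit of sums of squared moduli of Laurent polynomials. They asked whether the limit is needed. Scheiderer and Schmüdgen [22] showed that it is not, and asked in general when the moment property of an algebra comes from equality of the two cones.

The difficulty lies in dimension two. Irreducible curves were settled by Scheiderer [19], and equality always fails in real dimension at least three [12]. For surfaces, equality was known in the nonsingular compact case [21] (see [8] for a recent matrix version), on the cylinder over a circle [23], following Marshall's strip theorem [15], and on surfaces derived from these. For analytic surface germs, Ruiz [18] and Fernando [9] found the complete list in $\mathbb R^3$, and the later classification [10] also assumes embedding dimension three. In higher embedding dimension only families of examples seem to have been known [9, 11].

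Here we solve the local problem in full (Theorem 3). Nonnegative germs are sums of squares exactly when the normalization has rational singularities with real exceptional curves and its sheets are glued in a way expressed by one linear map. We also solve the global problem for irreducible surfaces with a nonconstant bounded polynomial (Proposition 7 and Theorem 12). The applications are the compact case (Corollary 13) and the question of [6] with $z\bar z$ replaced by an arbitrary polynomial (Theorem 14). Section 10 states what remains open.

The main new tool is an induction which projects from real points and turns scalar sums of squares into the vanishing of a cohomology group (Lemma 1). Several other ideas come from earlier work. Imposing real zeros goes back to Hilbert [13]. Over an algebraically closed field, the link between rational singularities and squares of integrally closed ideals is due to Lipman [14] and Cutkosky [7]. Our use of extreme functionals follows [5], and our treatment of their kernels follows [3, 4]. Bounded polynomials are described through a completion, as in [17]. The nonnormal germs we find resemble van Straten's weakly rational singularities [25]. The less elementary results that we quote are collected as Theorems A–E in the Appendix.

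## GENERAL CRITERIA

A *variety* is an integral quasi-projective $\mathbb R$-scheme. A closed point is *real* or *nonreal* according as its residue field is $\mathbb R$ or $\mathbb C$. A variety is *real* if it has a nonsingular real point, or equivalently if its function field is formally real. All surfaces are assumed real. Curves are integral and may be nonreal.

A nonreal curve on a nonsingular surface has finitely many real points, and finitely many blow-ups at real points remove them from its strict transform. A complete real curve $E$ with $H^1(E,\mathcal O_E)=0$ is isomorphic to $\mathbb P^1_{\mathbb R}$. Intersection numbers are computed over $\mathbb C$.

For an affine variety $V$, the elements of $\mathbb R[V]$ are called polynomials. We write $\mathscr P^+(V)$ for those which are nonnegative on $V(\mathbb R)$, and $\varSigma^2(V)$ for the sums of squares. "Bounded" means bounded on $V(\mathbb R)$. If $M$ is a linear space of functions, $M^n$ is the span of the $n$-fold products of its elements. If a discrete valuation $v$ has a formally real residue field, then

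$$v\Big(\sum g_i^2\Big)=2\min_i v(g_i). \tag{1}$$

A normal two-dimensional local ring with residue field $\mathbb R$ is *split rational* if it has a resolution $X$ with $H^1(X,\mathcal O_X)=0$ whose exceptional curves are all real. Regular rings are included.

### 1. Projecting from real points

**Lemma 1.** *Let $w$ be a real point of an affine noetherian $\mathbb R$-scheme $W$. Let $\mathcal C$ be a class of pairs $(Y,\mathcal L)$ in which $Y$ is projective over $W$ with fibres of dimension at most one, all curves in the fibre $Y_w$ are real, and $\mathcal L$ is a globally generated invertible sheaf.*

*Assume the following whenever $(Y,\mathcal L)\in\mathcal C$ and $E\subset Y_w$ is a curve with $\mathcal L\cdot E>0$. For all but finitely many real points $p\in E$, the ring $\mathcal O_{Y,p}$ is regular of dimension two and $(Y',\sigma^*\mathcal L(-E_p))\in\mathcal C$, where $\sigma\colon Y'\to Y$ is the blow-up of $p$ and $E_p$ is its exceptional curve.*

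*If $(Y,\mathcal L)\in\mathcal C$ and $H^1(Y,\mathcal L)=0$, then $H^1(Y,\mathcal O_Y)_w=0$.*

*Proof.* By the theorem on formal functions, it suffices to show that $H^1(T,\mathcal O_T)=0$ for every closed subscheme $T$ supported in $Y_w$. We use induction on $d=\deg\mathcal L|_T$, for all pairs at once.

Let $d=0$. A global section of $\mathcal L$ which vanishes identically on no irreducible component of $T$ has no zero on $T$. Hence $\mathcal O_T\cong\mathcal L|_T$. Since $H^2$ vanishes on $Y$, the group $H^1(T,\mathcal L|_T)$ is a quotient of $H^1(Y,\mathcal L)=0$.

Let $d>0$ and choose a curve $E\subset T$ with $\mathcal L\cdot E>0$. It has infinitely many real points. We can therefore take $p$ as in the hypothesis such that, near $p$, the curve $E$ is nonsingular and $T$ is a multiple of the divisor $E$. Let $T'\subset Y'$ agree with $T$ away from $E_p$ and with $\sigma^*T-E_p$ near $E_p$. Then $\mathcal L'=\sigma^*\mathcal L(-E_p)$ has degree $d-1$ on $T'$.

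The sheaves $\mathcal O_{Y'}$, $\mathcal O(E_p)$ and $\mathcal O(-E_p)$ have direct images $\mathcal O_Y$, $\mathcal O_Y$ and $\mathfrak m_p$, and no higher direct images. Consequently
$$H^1(T',\mathcal O_{T'})=H^1(T,\mathcal O_T),\qquad H^1(Y',\mathcal L')=H^1(Y,\mathfrak m_p\mathcal L).$$
The last group is zero because $H^1(Y,\mathcal L)=0$ and $\mathcal L$ is generated at $p$. The induction hypothesis applies to $T'$. ∎

### 2. Convex ideals

Let $Z$ be a real analytic set germ at $0\in\mathbb R^n$ of dimension one or two, and let $(R,\mathfrak m)$ be its ring of analytic function germs. This ring is reduced, excellent and henselian. Its normalization $\tilde R$ is a finite product of rings of normal germs. Each factor has residue field $\mathbb R$, and the one-dimensional factors are isomorphic to $\mathbb R\{t\}$. Put $S=\operatorname{Spec}R$ and $S^\circ=S\setminus\{\mathfrak m\}$.

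An ideal $I$ is *convex* if it contains every $h\in R$ such that $|h|\le\sum|g_i|$ on $Z$ for some $g_i\in I$. A proper convex ideal $I$ is *admissible* if every nonnegative element of $I$ is a sum of squares in $R$, and either $I$ is $\mathfrak m$-primary, or $R$ is normal and $I\neq0$.

Let $I=(g_0,\dots,g_r)$ be admissible. Denote by $Y\subset\mathbb P^r_S$ its blow-up and by $Y_0$ the closed fibre, and put $\mathcal L=I\mathcal O_Y$. There is a dense open immersion $j\colon S^\circ\to Y$ with complement $Y_0$. The equations of $Y$ define a real analytic set, proper over $Z$, which is the union of $Z\setminus\{0\}$ and the compact set $Y_0(\mathbb R)$.

**Lemma 2.** *With this notation:*

(i) *the ideals $I^{2^k}$ are admissible,*

(ii) *every real point of $Y_0$ is a limit of points of $Z\setminus\{0\}$,*

(iii) *$\mathcal O_Y$ is integrally closed in $j_*\mathcal O_{S^\circ}$, and all curves in $Y_0$ are real,*

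(iv) *$H^1(Y,\mathcal O_Y)=0$,*

(v) *$Y$ is regular at every nonreal point of $Y_0$.*

*Proof.* (i) Put $u=\sum g_i^2$ and let $|h|\le Cu$. Then $Cu+h$ is a nonnegative element of $I$, so $Cu+h=\sum a_i^2$. Since $a_i^2\le 2Cu$, each $a_i$ lies in $I$, and $h\in I^2$. Thus $I^2$ is admissible, and we iterate.

(ii) Suppose that a real point $y\in Y_0$ is not such a limit. After a linear change of generators, $y=[1:0:\dots:0]$. Then $g_1^2+\dots+g_r^2-\varepsilon g_0^2\ge0$ on $Z$ for small $\varepsilon>0$. As in (i), this function is a sum of squares of elements of $I$. But as a section of $\mathcal L^2$ it is negative at $y$, a contradiction.

We record a consequence. If $T\subset Y_0$ is a real point or a real curve, let $I_T$ consist of the elements of $I$ that vanish on $T$ as sections of $\mathcal L$. By (ii), inequalities between sections persist at the real points of $T$. Hence $I_T$ is convex. It contains $\mathfrak mI$, so it is admissible.

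(iii) Let $\mathcal F$ be a coherent sheaf with $\mathcal O_Y\subset\mathcal F\subset j_*\mathcal O_{S^\circ}$ whose local sections are bounded near every real point of $Y_0$. We claim that $\mathcal F=\mathcal O_Y$.

For some $N$ we have $I^N\mathcal F\subset\mathcal O_Y$. For large $n=2^k$, the sheaf $\mathcal F\mathcal L^n$ is globally generated, and its global sections lie in $H^0(Y,\mathcal L^{n-N})=I^{n-N}\subset R$. By compactness of $Y_0(\mathbb R)$, each such section $h$ satisfies $|h|\le C\sum|g_i|^n$. So $h\in I^n$ by (i), and the claim follows.

Integral sections are locally bounded, so the claim gives the first assertion. In particular, $Y$ is regular at the generic point of each curve $E\subset Y_0$.

Suppose that $E$ is nonreal. Let $\mathcal I_E$ be its ideal and $\mathfrak n$ the ideal of its finitely many real points. Near such a point $p$, generators $e_i$ of $\mathcal I_E$ have no common real zero other than $p$. The Łojasiewicz inequality gives $\sum|e_i|\ge c\operatorname{dist}(\cdot,p)^m$ for some $m$. Hence the claim applies to $\mathcal F=\mathcal O_Y+\mathfrak n^m(\mathcal O_Y:\mathcal I_E)$ for large $m$. This sheaf differs from $\mathcal O_Y$ at the generic point of $E$, a contradiction.

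(iv) Consider the pairs $(X,J\mathcal O_X)$ in which $X$ arises from $Y$ by successive blow-ups at regular real points of curves in the closed fibre, $J$ is admissible, and $J\mathcal O_X$ is invertible. We check the hypothesis of Lemma 1.

There is a morphism from $X$ to the blow-up of $J$. A curve $E$ on which $J\mathcal O_X$ has positive degree is not contracted. By (iii), the morphism is an isomorphism over the generic point of the image of $E$. Hence, for almost all real $p\in E$, the ring $\mathcal O_{X,p}$ is regular of dimension two and $J_p\mathcal O_X=\mathfrak m_pJ\mathcal O_X$. Since $J_p$ is admissible, the hypothesis holds. Apply Lemma 1 to $(Y,\mathcal L^{2^k})$ with $k$ large.

(v) Let $y\in Y_0$ be nonreal. If $y$ were isolated in $Y_0$, the normalization of $\mathcal O_{Y,y}$ would be a product of factors of $\tilde R$, which have residue field $\mathbb R$. So $y$ lies on a curve $E\subset Y_0$.

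For $n=2^k$ large, the admissible ideal $(I^n)_E$ equals $I\cdot H^0(Y,\mathcal I_E\mathcal L^{n-1})$. Its blow-up is therefore the blow-up $Y'$ of $Y$ along $\mathcal I_E$. By (iii), all curves in the closed fibre of $Y'$ are real, so none lies over $y$. Thus $Y'\to Y$ is finite near $y$, and by (iii) it is an isomorphism there. In other words, $E$ is a Cartier divisor at $y$. By (iv), $H^1(E,\mathcal O_E)=0$, so $E$ is nonsingular. Hence $Y$ is regular at $y$. ∎

### 3. Criterion for analytic germs

Let $\varLambda$ be the finite set of nonnormal points of $S^\circ$, that is, the branches of the singular curve. Let $\varDelta$ be the set of primes of $\tilde R$ lying over them. Denote by $\mathcal O_\varLambda$ and $\mathcal O_\varDelta$ the products of the normalizations of the rings $R/\lambda$ ($\lambda\in\varLambda$) and $\tilde R/\delta$ ($\delta\in\varDelta$). Each factor is $\mathbb R\{t\}$ or $\mathbb C\{t\}$, and in the first case the branch is called real. We have $\mathcal O_\varLambda\subset\mathcal O_\varDelta$. Define
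$$\partial\colon\tilde R\oplus\mathcal O_\varLambda\to\mathcal O_\varDelta,\quad \partial(g,h)=g|_\varDelta-h,\qquad R'=\{g\in\tilde R\colon g|_\varDelta\in\mathcal O_\varLambda\}.$$

**Theorem 3.** *For a real analytic set germ $Z$ of positive dimension, the following conditions are equivalent:*

(i) *every nonnegative analytic germ on $Z$ is a sum of squares of analytic germs,*

(ii) *every nonnegative analytic germ on $Z$ is a sum of two such squares,*

(iii) *$\dim Z\le2$ and*

- (a) *each two-dimensional factor of $\tilde R$ is split rational,*
- (b) *all branches in $\varDelta$ are real and $\partial$ is surjective,*
- (c) *$R$ contains every element of $R'$ that vanishes at all closed points of $\operatorname{Spec}\tilde R$.*

*In particular, a normal surface germ satisfies* (i) *if and only if it is split rational.*

*Proof.* The implication (ii)⇒(i) is trivial.

(iii)⇒(ii) Let $f\ge0$. If $f(0)>0$, then $f$ is a square, so assume that $f(0)=0$.

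We first show that $f=g\bar g$ with $g\in R_1\otimes\mathbb C$ for each factor $R_1$ of $\tilde R$. This is clear if $\dim R_1=1$ or if $f$ is zero in $R_1$. Otherwise take a resolution $X$ as in (a). A prime divisor of $X$ either has a formally real residue field, in which case $f$ has even order along it, or splits over $\mathbb C$ into two conjugate divisors. Hence $\operatorname{div}f=G+\bar G$ on $X_{\mathbb C}$, with $G$ effective.

Each exceptional curve $E$ is its own conjugate, so $G\cdot E=\bar G\cdot E=0$. By Theorem B, $G=\operatorname{div}g$ for some $g\in R_1\otimes\mathbb C$. Then $f/g\bar g$ is a positive unit, and its square root can be absorbed in $g$.

Thus $f=g\bar g$ in $\tilde R\otimes\mathbb C$. Also $f=h^2$ in $\mathcal O_\varLambda$. On each branch of $\varDelta$ we have $|g|=|h|$ for real $t$, so $g|_\varDelta=he^{i\theta}$ with $\theta\in\mathcal O_\varDelta$. By (b), $\theta=\partial(\alpha,\beta)$. Then $ge^{-i\alpha}$ restricts to $he^{-i\beta}$ on $\varDelta$. Its real and imaginary parts lie in $R'$, hence in $R$ by (c), and their squares add up to $f$.

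(i)⇒(iii) The bound on the dimension is the theorem of [12] that an excellent ring of real dimension at least three contains nonnegative elements which are not sums of squares.

*Step 1: (b) holds and $R'/R$ has finite length.* This is clear if $\varLambda=\varnothing$. Otherwise put $\mathfrak i=\bigcap_{\lambda\in\varLambda}\lambda$, and choose $b\in\mathfrak m$ outside all minimal primes and all $\lambda\in\varLambda$. The ring $\tilde R[1/b]$ maps onto the product of the residue fields of the primes in $\varDelta$. Let $\mathfrak j$ be the kernel. Some power of $\mathfrak j$ lies in the conductor, and hence in $\mathfrak iR[1/b]$.

Take $\vartheta\in\tilde R[1/b]$ with $\vartheta|_\varDelta\in\mathcal O_\varDelta$. Since $\mathcal O_\varDelta$ is finite over $R$, there are a monic $P\in R[T]$ and $N\ge1$ with $P(\vartheta)\in b^{-N}\mathfrak i$. Let $I$ be the smallest convex ideal containing $\mathfrak i$ and $b^N$. It is admissible. Let $Y$ be its blow-up and $Y_b=\operatorname{Spec}R[I/b^N]$. Then $\vartheta$ is integral over $\mathcal O(Y_b)$.

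The closure of $\lambda\in\varLambda$ in $Y$ has one closed point $y_\lambda$. This point is singular, hence real by Lemma 2(v). By Lemma 2(ii), some element of $\mathfrak i+b^NR$ is nonzero at $y_\lambda$ as a section of $\mathcal L$. The elements of $\mathfrak i$ vanish there, so $y_\lambda\in Y_b$.

Let $\tilde Y$ be the normalization of $Y$. By Lemma 2(iii), the sheaf $\mathcal O_{\tilde Y}/\mathcal O_Y$ is supported on the closure of $\varLambda$, which lies in $Y_b$. So $\vartheta$ defines a global section of this sheaf. By Lemma 2(iv), the section lifts to $H^0(\tilde Y,\mathcal O)=\tilde R$. Therefore

$$\vartheta=\alpha+\beta,\qquad\alpha\in\tilde R,\quad\beta\in\mathcal O(Y_b)\subset R[1/b]. \tag{2}$$

Here $\beta|_\varLambda\in\mathcal O_\varLambda$, and both $\alpha$ and $\beta$ have real constant terms on every branch. As $\vartheta|_\varDelta$ is an arbitrary element of $\mathcal O_\varDelta$, we obtain (b).

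By (2), the image of $\mathfrak j$ in $\tilde R[1/b]/R[1/b]$ is a finite $R$-module. Multiplication by $b$ is onto on this module, so it is zero by Nakayama's lemma. Hence $R'\subset R[1/b]+\mathfrak j=R[1/b]$, and $R'/R$ is supported at $\mathfrak m$.

*Step 2: (c) holds.* Let $\mathfrak r$ be the Jacobson radical of $R'$. By Step 1, $\mathfrak r^N\subset R$ for some $N$. Suppose that $\mathfrak r\not\subset R$. Take the largest $k$ with $\mathfrak r^k\not\subset R$, and choose $g\in\mathfrak r^k\setminus R$.

For every $a\in g+\mathfrak m$, the square $a^2$ is a nonnegative element of $R$. Hence $a^2=\sum a_i^2$ with $a_i\in\mathfrak m$. Along any real arc $\tilde R\to\mathbb R\{t\}$, the order of $a$ is the least of the orders of the $a_i$. By subtracting a real multiple of a suitable $a_i$, we can raise the order of $a$ along a given arc, unless it is already infinite, without lowering it along any other. Thus $g+\mathfrak m$ contains elements of arbitrarily high order along any finite set of arcs.

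Take a sequence of arcs containing all one-dimensional factors of $\tilde R$ and infinitely many distinct real branches on each two-dimensional factor. The completions of the factors are domains, so only the zero element of the completion of $R'$ vanishes on all these arcs. By Chevalley's lemma, sufficiently high order along sufficiently many of them forces membership in $\mathfrak r^N$. Thus $g+\mathfrak m$ meets $R$, a contradiction.

*Step 3: (a) holds.* Let $R_1$ be a two-dimensional factor of $\tilde R$. Let $\mathfrak c\subset R_1$ consist of the elements vanishing at the closed point and on $\varDelta$. Extended by zero to the other factors, they lie in $R$ by (c). Every point of $Z\setminus\{0\}$ off the singular curve lifts to the normalization. So a nonnegative element of $\mathfrak c$ is nonnegative on $Z$, and is therefore a sum of squares in $R_1$.

Choose a resolution $X$ of $R_1$, with at least one exceptional curve, on which the union $\varGamma$ of the nonreal exceptional curves has no real point. The closed fibre has real points, so it contains a real curve. Let $\varDelta_X$ be the strict transform of $\varDelta$. Choose an effective exceptional divisor $G$ of full support such that $L=-\varDelta_X-G$ is very ample.

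The ideal $I=H^0(X\setminus\varGamma,L)\subset\mathfrak c$ is defined by orders of vanishing along real curves and real branches. It is thus convex, and admissible in $R_1$. Its blow-up $Y$ contains $X\setminus\varGamma$ as an open subset. By Lemma 2(ii) and properness of $X$, this subset contains all real points of $Y_0$. Parts (iii)–(v) of Lemma 2 now show that $Y$ is a resolution of the required kind. ∎

**Example 4.** For the Whitney umbrella, $\tilde R=\mathbb R\{s,t\}$, $\mathcal O_\varDelta=\mathbb R\{t\}$, $\mathcal O_\varLambda=\mathbb R\{t^2\}$ and $R=R'$, so (iii) holds.

A union of coordinate planes in $\mathbb R^n$ can be viewed as a graph whose vertices are the axes. Conditions (a) and (c) always hold, and the cokernel of $\partial$ is the first cohomology of the graph. So (iii) holds exactly for forests.

### 4. Real and nonreal curves

We turn to algebraic surfaces. Let $U$ be a normal surface with function field $F$. For a Weil divisor $L$, put $H^0(U,L)=\{g\in F^*\colon\operatorname{div}g+L\ge0\}\cup\{0\}$. Call $f\in F$ *nonnegative* if it is nonnegative at the nonsingular real points where it is defined. Such an $f$ has even order along every real curve.

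We say that $U$ has the *square property* if, for every divisor $L$, each nonnegative $f\in H^0(U,2L)$ is a sum of squares of elements of $H^0(U,L)$. Let $\mathcal N(U)$ be the set of valuations of $F$ given by the nonreal curves of $U$. By (1), the square property says that each nonnegative $f\in F^*$ can be written as

$$f=\sum g_i^2,\qquad v(g_i)\ge\lfloor v(f)/2\rfloor, \tag{3}$$

where the inequalities hold for all $v\in\mathcal N(U)$. It therefore passes to every normal model $U'$ of $F$ with $\mathcal N(U')\subset\mathcal N(U)$. In particular, real curves may be added or removed at will.

**Lemma 5.** *Let $V$ be a normal affine surface, $L$ a divisor, $g_0\in H^0(V,L)$, and $\mathfrak a\subset\mathbb R[V]$ an ideal of finite codimension. There is $g\in g_0+\mathfrak aH^0(V,L)$ such that $\operatorname{div}g+L$ is a real curve, different from finitely many given curves.*

*Proof.* Let $V^\circ$ be the complement of the singular points and the zeros of $\mathfrak a$. Some finite-dimensional subspace $\mathcal H\subset\mathfrak aH^0(V,L)$ embeds $V^\circ$ in a projective space. By Bertini's theorem, the zero divisor on $V^\circ$ of a general $g\in g_0+\mathcal H$ is nonsingular, irreducible and different from the given curves. The members of $g_0+\mathcal H$ with a simple zero somewhere on $V^\circ(\mathbb R)$ form a nonempty Euclidean open set, and this set contains general members. ∎

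**Lemma 6.** *Let $V$ be an affine surface.*

(i) *If $\mathscr P^+(V)=\varSigma^2(V)$, then $V(\mathbb R)$ has no isolated points.*

(ii) *If $V$ is normal, then $\mathscr P^+(V)=\varSigma^2(V)$ if and only if $V$ has the square property.*

*Proof.* (i) Suppose that $V\subset\mathbb A^n$ and that $0$ is isolated in $V(\mathbb R)$. Some coordinate $x_i$ is not in $\mathfrak m_0^2$. For large $C$, the polynomial $x_i+C|x|^2$ is nonnegative. It is not a sum of squares, since a sum of squares vanishing at $0$ lies in $\mathfrak m_0^2$.

(ii) The square property with $L=0$ gives equality of the cones. Conversely, let $f\in H^0(V,2L)$ be nonnegative. By Lemma 5, there is $g$ such that $\operatorname{div}g-L$ is a real curve $C$. Then $g^2f$ is a polynomial, and it lies in $\mathscr P^+(V)$ by (i). Write $g^2f=\sum a_i^2$. By (1), each $a_i$ vanishes on $C$, so $a_i/g\in H^0(V,L)$. ∎

We next reduce the problem to normal surfaces. Let $\nu\colon\tilde V\to V$ be the normalization. We say that $V$ is *glued at real points* if there is a finite set $\varTheta\subset\tilde V(\mathbb R)$ with a partition such that $\mathbb R[V]$ consists of the polynomials on $\tilde V$ that are constant on each class.

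A second partition of $\varTheta$ puts two points in one class when no bounded polynomial on $\tilde V$ separates them. The *gluing graph* is the bipartite graph whose vertices are the classes of the two partitions. Each $p\in\varTheta$ is an edge joining the two classes that contain it. Two parallel edges count as a cycle.

**Proposition 7.** *An affine surface $V$ satisfies $\mathscr P^+(V)=\varSigma^2(V)$ if and only if $\mathscr P^+(\tilde V)=\varSigma^2(\tilde V)$, $V$ is glued at real points, and the gluing graph has no cycles.*

*Proof.* Put $A=\mathbb R[V]$ and $\tilde A=\mathbb R[\tilde V]$, and let $\mathfrak c$ be the conductor.

*Necessity.* Call $g\in\tilde A$ a *real prime* if $\operatorname{div}g$ is a real curve not contained in the zero set of $\mathfrak c$. By Lemma 5, real primes can have prescribed jets at finitely many points.

For a real prime $g$, put $I_n=A\cap g^n\tilde A$. By (1), a nonnegative element of $I_{2n}$ is a sum of squares of elements of $I_n$. Hence $h\in I_{2n}$ lies in $I_n^2$ whenever it is *dominated*, meaning that $|h|\le\sum a_i^2$ on $V(\mathbb R)$ for some $a_i\in I_n$. We also use the following fact about a closed point $p\in\tilde V$.

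$(*)$ *If $I_{2n}=I_n^2$ locally at $\nu(p)$ for all $n$, then $gx\in A$ for some $x\in\tilde A$ with $x(p)\ne0$.*

Indeed, otherwise $I_1\subset g\mathfrak m_p$. Then $g^n\mathfrak c\subset I_n\subset g^n\mathfrak m_p^n$ locally for all $n=2^k$, which forces $\mathfrak c=0$.

*$V$ is normal at each nonreal point $y$.* The module $I_{2n}/I_n^2$ has finite support. If the class of $h$ is supported at nonreal points, then $sh\in I_n^2$ for some $s\in A$ without real zeros. Since $1/s$ has polynomial growth on $V(\mathbb R)$, the element $h$ is dominated. So $(*)$ applies to every $p$ over $y$ and every real prime.

If $y$ had two preimages $p,p'$, a real prime with $g(p)\neq0=g(p')$ would contradict $(*)$. Thus there is just one preimage $p$. It has the same residue field as $y$, so we may take $x(p)=1$ in $(*)$. By prescribing $g$ modulo $\mathfrak m_p^{k+1}$, we get $\mathfrak m_p^k\subset A+\mathfrak m_p^{k+1}$ for all $k$. Nakayama's lemma gives $\mathcal O_{V,y}=\mathcal O_{\tilde V,p}$.

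It follows that the zero set $\varTheta$ of $\mathfrak c$ in $\tilde V$ is finite and has real image. By Lemma 6(i), $\nu$ maps $\tilde V(\mathbb R)$ onto $V(\mathbb R)$.

*All points of $\varTheta$ are real.* Suppose that $p\in\varTheta$ is not. Choose a real prime $g$ with $g(p)\ne0$ which lies in $\mathfrak c$ locally at each real point of $\varTheta$. The elements $x\in\tilde A$ with $g^nx\in\mathfrak c$ have no common real zero. Hence every element of $I_{2n}$ is dominated. Now $(*)$ gives an element of $A$ that is nonzero at $p$ but zero at a real preimage of $\nu(p)$, which is impossible.

*$V$ is glued at real points.* It suffices to show that the ideal $\mathfrak r\subset\tilde A$ of $\varTheta$ lies in $A$. Otherwise take the largest $k$ with $\mathfrak r^k\not\subset A$. Choose a real prime $g\in\mathfrak r^k\setminus A$ whose class in $\mathfrak r^k/\mathfrak r^{k+1}$ is supported at a single point $p$. Since $g^2\in A$, there are $b_i\in\tilde A$ with

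$$b_ig\in A,\qquad\sum b_i^2=1. \tag{4}$$

Some $b_i(p)$ is nonzero, and $b_ig\equiv b_i(p)g$ modulo $\mathfrak r^{k+1}$. Hence $g\in A$, a contradiction.

*The graph has no cycles.* Suppose that the edge $p$ lies on a cycle. Choose a real prime $g$ equal to $-1$ at $p$ and to $1$ on the rest of $\varTheta$. Again $g^2\in A$, so (4) holds. The unit vector $b=(b_i)$ is constant on the classes of the second partition, and $bg$ is constant on those of the first. Going round the cycle gives $b(p)=-b(p)$, a contradiction.

Finally, choose a real prime $g\in\mathfrak c$. If $f\in\mathscr P^+(\tilde V)$, then $g^2f=\sum a_i^2$ in $A$, and each $a_i/g$ lies in $\tilde A$. So $f\in\varSigma^2(\tilde V)$.

*Sufficiency.* We may assume that $\varTheta\neq\varnothing$. Let $f\in\mathscr P^+(V)$ and write $f=|g|^2$ with $g\in\tilde A^m$. Denote by $[p]$ the class of $p$ in the second partition. Since the graph is a forest, we can choose an orthogonal matrix $O_w$ for each class $w$ of that partition so that $O_{[p]}g(p)$ depends only on $\nu(p)$.

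Choose polynomials $s_w\ge0$ on $\tilde V$ with $\sum s_w=1$ and $s_w=1$ on $w$. They are obtained by interpolation on an interval, composed with a bounded polynomial that separates the classes. The vector $g'=\sum s_wO_wg$ has entries in $A$. The polynomial $f-|g'|^2$ is nonnegative and vanishes on $\varTheta$. It is thus a sum of squares of elements of $\tilde A$ vanishing on $\varTheta$, and these lie in $A$. ∎

### 5. Standard surfaces

A *standard surface* is a normal surface $Y$ with a projective morphism $\pi\colon Y\to W$ onto a normal affine variety, such that $W(\mathbb R)$ is compact and one of the following holds.

**(A)** $W$ is a surface whose local rings at nonreal points are factorial, and $\pi$ is an isomorphism outside finitely many real points of $W$. The surface $Y$ is nonsingular along the fibres over real points, all curves in these fibres are real, and $R^1\pi_*\mathcal O_Y=0$.

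**(B)** $W$ is a curve, and $Y$ arises from a $\mathbb P^1$-bundle over $W$ by successive blow-ups of real points.

Let $y$ be a nonreal point of $Y$. An *order valuation* at $y$ is a valuation $v$ of $F$, with value group $\mathbb Z$ and centre $y$, whose ideals $\mathfrak a_n=\{g\in\mathcal O_{Y,y}\colon v(g)\ge n\}$ satisfy $\mathfrak a_{2n}=\mathfrak a_n^2$ for all $n$. There is at most one at each point. Indeed, $\mathfrak a_{2^k}=\mathfrak m_y^{2^k}$, so
$$v(g)=\sup\{2^k/j\colon g^j\in\mathfrak m_y^{2^k}\},\qquad g\in\mathfrak m_y.$$
At a nonsingular point it is the valuation of the ordinary blow-up. A finite set of order valuations is *scattered* if no two of the centres lie over the same nonreal point of $W$.

**Proposition 8.** *Let $Y$ be a standard surface and $\mathcal V$ a scattered set. Then each nonnegative $f\in F^*$ has a representation (3) valid for all $v\in\mathcal N(Y)\cup\mathcal V$.*

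*Proof.* Put $B=\mathbb R[W]$.

*Step 1: the modules $M$ and $N$.* Blow up the nonsingular centres of the valuations in $\mathcal V$, and let $\mathcal V'$ be the set of the remaining valuations. These occur only in case (A), at nonreal singular points of $W$. Next blow up real points until the curves along which $f$ has odd order have no real points.

We get a locally factorial surface $U$ over $W$ with $H^1(U,\mathcal O_U)=0$. Each nonreal curve in a fibre is a copy of $\mathbb P^1_{\mathbb C}$ whose normal bundle has degree $0$ or $-1$. In a fibre over a real point, these curves are pairwise disjoint.

Write $\operatorname{div}f=H-2L$ with $H$ reduced and effective. As a section of $\mathcal O(2L)$, the function $f$ is strictly positive on $U(\mathbb R)$.

A real curve $E$ in a fibre is not a component of $H$, so $2L\cdot E=H\cdot E\ge0$. On a curve $\mathbb P^1_{\mathbb C}$ in a fibre, the degree of $H$ is at least $-1$, because $H$ is reduced. This degree is even, so it is nonnegative too. By Theorem B, $\mathcal O(L)$ is globally generated.

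Fix a closed point $w\in W$ and work over $\operatorname{Spec}B_w$. Every globally generated coherent sheaf on $U$ has $H^1=0$, since $H^1(\mathcal O_U)$ and all $H^2$ vanish. If sections $k_1,\dots,k_s$ generate $\mathcal O(L)$, the kernel of $\mathcal O(L)^{\oplus s}\to\mathcal O(2L)$ is globally generated by the Koszul relations. Hence

$$H^0(U,2L)_w=\sum k_i\,H^0(U,L)_w. \tag{5}$$

Define finite $B$-modules
$$\begin{aligned}
M&=\{g\in H^0(U,L)\colon v(g)\ge\lfloor v(f)/2\rfloor\text{ for }v\in\mathcal V'\},\\
N&=\{h\in H^0(U,2L)\colon v(h)\ge2\lfloor v(f)/2\rfloor\text{ for }v\in\mathcal V'\}.
\end{aligned}$$
Then $f\in N$, and $N=M^2$. At the centres of $\mathcal V'$ the latter equality reads $\mathfrak a_{2n}=\mathfrak a_n^2$, and elsewhere it follows from (5). We must show that $f$ lies in the cone $Q\subset N$ of sums of squares of elements of $M$.

*Step 2: an extreme functional.* Let $g_1,\dots,g_r$ generate $M$ and put $u=\sum g_i^2$. The space $N$ is spanned by the elements $bg^2$, where $b\in B$ and $g$ is either $g_i$ or $g_i+g_j$ with $i\ne j$. By Theorem A, for large $c$ we have
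$$2cu\pm bg^2=(c\pm b)g^2+c(2u-g^2)\in Q.$$
So $u$ is an order unit for $Q$. The linear functionals $\ell$ with $\ell(Q)\ge0$ and $\ell(u)=1$ thus form a convex set which is compact for pointwise convergence.

Suppose that $f\notin Q$. By separation and the Krein–Milman theorem, some extreme point $\ell$ of this set satisfies $\ell(f)\le0$.

For $b\in B$, Theorem A gives $0\le\ell(b^2\,\cdot\,)\le c\ell$ on $Q$. By extremality, $\ell(b^2\,\cdot\,)$ is a multiple of $\ell$. Since squares span $B$, there is a real point $w\in W$ with $\ell(bh)=b(w)\ell(h)$ for all $b\in B$ and $h\in N$. The kernel $K$ of the semidefinite form $(g,h)\mapsto\ell(gh)$ is therefore a submodule of $M$ containing $\mathfrak m_wM$.

*Step 3: $\ell$ is an evaluation.* Work over $\operatorname{Spec}B_w$, and let $T\subset U_w$ be the zero scheme of the sections in $K$. It is nonempty, for otherwise (5) would give $\ell=0$.

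Take a closed point $p\in T$ and trivialize $\mathcal O(L)$ there. Let $e\colon M\to\mathbb C$ and $e_2\colon N\to\mathbb C$ be the evaluations at $p$. The nonzero map $e$ factors through the finite-dimensional space $M/K$, so $|e(g)|^2\le c\,\ell(g^2)$ for some $c$. Thus $c\ell\pm\operatorname{Re}e_2$ and $c\ell\pm\operatorname{Im}e_2$ are nonnegative on $Q$. By extremality, $e_2$ is a nonzero complex multiple of $\ell$. In particular, $\dim M/K=1$.

The sheaf $\mathcal I_T(L)$ is generated by $K$, so its $H^1$ vanishes, and $M/K$ maps onto $H^0(T,\mathcal O_T(L))$. Hence $\mathcal O_T(L)\cong\mathcal O_T$ and $H^0(T,\mathcal O_T)=\mathbb R$. So $T$ remains connected over $\mathbb C$. If $T$ had no real point, it would be supported on a disjoint union of nonreal points and copies of $\mathbb P^1_{\mathbb C}$, which is disconnected over $\mathbb C$.

We may therefore take $p$ real. Then $\ell$ is a positive multiple of evaluation at $p$, and $\ell(f)>0$, a contradiction. ∎

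### 6. Contracting nonreal curves

**Lemma 9.** *Let $U$ have the square property, and let $U(\mathbb R)$ be compact and consist of nonsingular points. Let $L$ be a divisor such that $M=H^0(U,L)$ has no real base point.*

(i) *$H^0(U,nL)=M^n$ for all $n=2^k$.*

(ii) *Suppose that $L$ is Cartier and globally generated, that $U\to W$ is a morphism to an affine variety, and that $g_0,\dots,g_r$ generate $M$ over $\mathbb R[W]$. Let $\varphi\colon U\to\mathbb P^r_W$ be the associated morphism and $Y$ the closure of its image. Then $\varphi_*\mathcal O_U=\mathcal O_Y$ and $Y(\mathbb R)=\varphi(U(\mathbb R))$.*

*Proof.* (i) Some sum $u$ of squares of elements of $M$ is strictly positive on $U(\mathbb R)$. For $h\in H^0(U,2L)$ and large $c$, the section $cu+h$ is nonnegative and so lies in $M^2$. Hence $h\in M^2$. Now iterate.

(ii) If $h$ is regular on $\{g_i\ne0\}\subset U$, then $hg_i^n\in H^0(U,nL)=M^n$ for large $n=2^k$. So $h$ is regular on the corresponding affine chart of $Y$. This proves the first equality.

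Suppose that $y\in Y(\mathbb R)\setminus\varphi(U(\mathbb R))$. Choose sections $h_j\in M$ whose only common zero on $Y$ is $y$, and $g\in M$ with $g(y)\ne0$. For small $\varepsilon>0$, the section $\sum h_j^2-\varepsilon g^2$ is nonnegative on $U(\mathbb R)$ and negative at $y$. This contradicts the square property. ∎

**Lemma 10.** *Let $X$ be a nonsingular projective surface and $D$ a reduced divisor with $B=\mathcal O(X\setminus D)\ne\mathbb R$. There are a morphism $\pi\colon X\to\bar W$ onto a normal projective curve or surface, with $\pi_*\mathcal O_X=\mathcal O_{\bar W}$, and an effective ample divisor $H$ on $\bar W$, such that $W=\bar W\setminus H$ and $X_0=\pi^{-1}(W)$ have the following properties:*

(i) *$X\setminus D\subset X_0$ and $\mathbb R[W]=B$,*

(ii) *$D\cap X_0$ is a union of curves lying in fibres, and it contains no whole fibre if $W$ is a curve.*

*Proof.* Choose $b\in B$ whose polar divisor $P$ has maximal support. A general linear combination of two functions has the poles of both, so $B=\mathcal O(X\setminus P)$. The system $|P|$ has no fixed component. By Theorem C and Stein factorization, a multiple of $P$ equals $\pi^*H$ for some $\pi$ and $H$ as stated. This gives (i).

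Removing from $X_0$ a curve that is not contracted enlarges the ring of regular functions. This is seen on $W$ if $W$ is a surface, and on the generic fibre otherwise. If $W$ is a curve, removing a whole fibre has the same effect. Since $\mathcal O(X\setminus D)=\mathcal O(X_0)$, we get (ii). ∎

**Lemma 11.** *In the situation of Lemma 10, assume that $D(\mathbb R)=\varnothing$ and that $X\setminus D$ has the square property. Let $\varGamma\subset X_0$ be a finite union of curves in fibres which contains $D\cap X_0$, has no real point, and contains no whole fibre if $W$ is a curve.*

*Then there is a birational morphism $X_0\to Y$ contracting exactly $\varGamma$, where $Y$ is locally factorial and projective over $W$, and $Y(\mathbb R)=X(\mathbb R)$.*

*Proof.* The intersection form on $\varGamma$ is negative definite, by the Hodge index theorem or Zariski's lemma. The surface $U=X_0\setminus\varGamma$ has the square property. Let $L$ be very ample on $X$.

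We first check that $H^0(U,L)$ is a finite $B$-module. Choose $G$ supported on $\varGamma$ with $(L+G)\cdot C\le0$ for all curves $C\subset\varGamma$. For nonzero $g\in H^0(U,L)$, write $\operatorname{div}g+L+G=E_+-E_-$ on $X_0$, with $E_\pm$ effective and without common components. Then $E_-$ is supported on $\varGamma$, and
$$0\ge(L+G)\cdot E_-\ge-E_-^2.$$
Hence $E_-=0$, and $H^0(U,L)=H^0(X_0,L+G)$ is finite.

The morphism $\varphi$ of Lemma 9(ii) is now an open immersion into $Y$ with $\varphi_*\mathcal O_U=\mathcal O_Y$. So $Y$ is normal, $Y\setminus U$ is finite, and $Y(\mathbb R)=U(\mathbb R)$. Every curve of $Y$ meets $U$. By Zariski's main theorem, the birational map from $X_0$ to $Y$ is therefore a morphism, and it contracts exactly $\varGamma$.

In particular, $Y$ does not depend on $L$. By construction, the image of $L$ is Cartier on $Y$. Every divisor on $X$ is a difference of very ample ones, so $Y$ is locally factorial. ∎

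### 7. Criterion for affine surfaces

**Theorem 12.** *Let $V$ be a normal affine surface with a nonconstant bounded polynomial. Then the following conditions are equivalent:*

(i) *$\mathscr P^+(V)=\varSigma^2(V)$,*

(ii) *$\mathcal N(V)=\mathcal N(Y)\cup\mathcal V$ for some standard surface $Y\to W$ with the same function field and some scattered set $\mathcal V$.*

*If* (i) *holds, then $\mathbb R[W]$ can be taken to be the ring of bounded polynomials on $V$.*

Together with Proposition 7, this settles all irreducible affine surfaces with a nonconstant bounded polynomial.

*Proof.* (ii)⇒(i) Apply Proposition 8 and Lemma 6.

(i)⇒(ii) Let $X$ be a nonsingular projective completion of the nonsingular locus of $V$. Let $D$ be the union of the nonreal curves in the boundary. After blowing up real points, $D(\mathbb R)=\varnothing$. Since $\mathcal N(X\setminus D)=\mathcal N(V)$, the surface $X\setminus D$ has the square property.

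A bounded polynomial has no pole along a real curve of $X$, and $X(\mathbb R)$ is compact. Hence $\mathcal O(X\setminus D)$ is the ring of bounded polynomials, and Lemma 10 applies. Lemma 9(ii) with $L=0$ gives $W(\mathbb R)=\pi(X(\mathbb R))$. In particular, $W(\mathbb R)$ is compact.

*Step 1: construction of $Y$.* If $W$ is a surface, let $\varGamma$ consist of all nonreal curves in the fibres of $X_0\to W$. If $W$ is a curve, let $\varGamma$ consist of all nonreal curves in fibres over real points, together with all components but one of each fibre over a nonreal point. The component left out is chosen outside $D$.

This is a finite union, because almost all fibres over a curve are nonsingular and every fibre over a real point has a real point. Blow up real points until $\varGamma(\mathbb R)=\varnothing$. Lemma 11 gives a locally factorial surface $Y\to W$ with the square property. Its real points are nonsingular, and all curves in its fibres over real points are real.

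*Step 2: the fibres over real points.* Fix $w\in W(\mathbb R)$. Consider the pairs $(Y_1,\mathcal L)$ in which $Y_1$ arises from $Y$ by blowing up real points over $w$ and $\mathcal L$ is globally generated.

Let $E$ be a curve over $w$ with $\mathcal L\cdot E>0$. The image of the morphism $\varphi$ of Lemma 9(ii) dominates $W$ and contains a curve in a fibre, so it is a surface. Since $\varphi$ is proper and $\varphi_*\mathcal O=\mathcal O$, it is an isomorphism outside finitely many points of its image. Hence $\mathfrak m_p\mathcal L$ is globally generated for almost all real $p\in E$. This is the hypothesis of Lemma 1.

Taking $\mathcal L$ sufficiently ample on $Y$, we get $(R^1\pi_*\mathcal O_Y)_w=0$. Every curve in the fibre is then isomorphic to $\mathbb P^1_{\mathbb R}$. These curves are Cartier divisors, so $Y$ is nonsingular along the fibre.

*Step 3: $Y$ is standard.* If $W$ is a surface, then $Y\to W$ is finite, hence an isomorphism, over each nonreal point. So (A) holds.

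Let $W$ be a curve. By Step 2, the generic fibre has genus zero. By flatness, each fibre has Euler characteristic one over the residue field of its base point. A fibre over a nonreal point has the form $mE$ with $E$ Cartier and $E^2=0$. Thus $1=m\chi(\mathcal O_E)$, so $m=1$ and $E\cong\mathbb P^1_{\mathbb C}$. Hence $Y$ is nonsingular.

Contracting $(-1)$-curves in the reducible fibres, all of which consist of real curves, gives a smooth conic bundle. Its fibres over real points have real points. By Theorem D it has a section, so it is a $\mathbb P^1$-bundle. So (B) holds.

*Step 4: the remaining valuations.* The set $\mathcal V=\mathcal N(V)\setminus\mathcal N(Y)$ consists of the valuations of the components of $\varGamma$ not contained in $D$. Let $E$ be such a component, $y\in Y$ its image, and $\mathfrak a_n$ its valuation ideals at $y$. The point $y$ is nonreal.

Choose a divisor $L$ on $Y$, not passing through $y$, such that $\mathfrak a_n\mathcal O(L)$ and $\mathfrak a_{2n}\mathcal O(2L)$ are globally generated. Apply Lemma 9(i) to $L-nE$ on the complement in $X_0$ of the other components of $\varGamma$. It gives
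$$H^0(Y,\mathfrak a_{2n}\mathcal O(2L))=H^0(Y,\mathfrak a_n\mathcal O(L))^2.$$
Hence $\mathfrak a_{2n}=\mathfrak a_n^2$, and $\mathcal V$ consists of order valuations. In particular, their centres are distinct. In case (A) this means that $\mathcal V$ is scattered.

In case (B), suppose that two centres lie on one fibre $E$ over a nonreal point. The two valuations then belong to the exceptional curves $E_1,E_2$ of ordinary blow-ups. In Step 1 we could have left out $E_1$ instead of $E$. On the resulting surface, the intersecting curves $E$ and $E_2$ would be contracted to the same point. This would give two order valuations with one centre, which is impossible. ∎

## APPLICATIONS

### 8. Compact surfaces

Scheiderer's theorem [21] treats nonsingular surfaces with compact real locus. We can now say exactly which singularities are allowed.

**Corollary 13.** *Let $V$ be an affine surface with $V(\mathbb R)$ compact. Then $\mathscr P^+(V)=\varSigma^2(V)$ if and only if $V$ is glued at real points, and its normalization is split rational at every real point and factorial at every nonreal point.*

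*Proof.* All polynomials on $\tilde V$ are bounded, so a gluing graph cannot have cycles. By Proposition 7, we may assume that $V$ is normal. If the cones are equal, Theorem 12 gives a standard surface of type (A) with $W=V$. Conversely, resolving the real singular points gives a standard surface $Y$ with $\mathcal N(Y)=\mathcal N(V)$. ∎

### 9. Denominators in the 17th Hilbert problem

Call a nonzero $q\in\mathbb R[x,y]$ a *universal denominator* if for every nonnegative $p\in\mathbb R[x,y]$ there is $n$ such that $q^{2n}p$ is a sum of squares of polynomials. The question of [6] was whether $x^2+y^2$ is one.

Take the union of the nonreal components of the projective curve $q=0$. Blow up real points of $\mathbb P^2$ until its strict transform $D$ has no real point. Let $X$ be the resulting surface and $K_X$ its canonical class.

**Theorem 14.** *The polynomial $q$ is a universal denominator if and only if one of the following holds:*

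(a) *$D$ is connected and supports a divisor of positive self-intersection, all curves disjoint from $D$ are real, and $T\cdot(T+K_X)<0$ for every nonzero effective divisor $T$ disjoint from $D$,*

(b) *$D$ is a nonempty union of fibres of a morphism $X\to\mathbb P^1$ whose general fibre is an irreducible rational curve.*

*Proof.* By Lemma 6, $q$ is a universal denominator exactly when the affine surface $\{q\ne0\}$ has the square property. This surface has the same nonreal curves as $X\setminus D$.

The group $\operatorname{Pic}X=\operatorname{Pic}X_{\mathbb C}$ is a unimodular lattice. A curve $C$ without real points has even intersection number with every divisor. Hence

$$C\sim2M\quad\text{for some divisor }M. \tag{6}$$

*Necessity.* By Hilbert's theorem [13], $D\ne\varnothing$. Take a component $C$ of $D$ and a function $f$ with $\operatorname{div}f=C-2M$. Near each real point, $f$ is a unit times a square. Since $X(\mathbb R)$ is connected, we may assume that $f$ is nonnegative. The square property gives a nonzero $g\in H^0(X\setminus D,M)$. Then $g^2/f$ is regular on $X\setminus D$ and has odd order along $C$. So it is a nonconstant bounded polynomial on $\{q\neq0\}$, and the proof of Theorem 12 applies to $(X,D)$.

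We claim that the set $\varGamma$ in that proof is empty. A component $C$ of $\varGamma$ would satisfy (6) after the further blow-ups. The image of $M$ in $Y$ is Cartier, and its pull-back is $M+G$ with $G$ an integral divisor supported on $\varGamma$. Then $C+2G$ is orthogonal to all components of $\varGamma$. Negative definiteness gives $C=-2G$, which is impossible.

So no further blow-ups were made, and $X\setminus D$ itself is standard. In case (A), $D$ is the support of the nef divisor $\pi^*H$ of Lemma 10, which has positive square. Hence $D$ is connected. The curves disjoint from $D$ are the exceptional curves over $W$, and Theorem E gives (a). In case (B), the curve $\bar W$ is rational by Lüroth's theorem, and (b) holds.

*Sufficiency.* Assume (a). Then $\mathcal O(X\setminus D)$ has transcendence degree two, so $W$ in Lemma 10 is a surface. Since $D$ is connected, $X_0=X\setminus D$. All exceptional curves are real. Hence $W$ is nonsingular at nonreal points, and $W(\mathbb R)=\pi(X(\mathbb R))$ is compact. By Theorem E, $X\setminus D$ is standard of type (A).

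Assume (b). Conjugation acts trivially on $\operatorname{Pic}X_{\mathbb C}$, so every complex curve of negative self-intersection is defined over $\mathbb R$. Thus $X$ arises from a smooth conic bundle by blowing up real points. That bundle has a divisor of degree one on the fibres, since it has one over $\mathbb C$. It is therefore a $\mathbb P^1$-bundle. As $D$ has no real points, it lies over nonreal points of $\mathbb P^1$. So $X\setminus D$ is standard of type (B).

In both cases, Proposition 8 completes the proof. ∎

**Example 15.** A polynomial with positive definite homogenization and positive degree satisfies (a) with $X=\mathbb P^2$; this case is in [21]. The polynomial $x^2+y^2$ satisfies (b) for the pencil of lines through the origin; this is the result of [22].

Let $q$ be an irreducible nonnegative sextic whose projective curve has $k$ real points, infinitely near ones included, all of multiplicity two. Then $D\sim-2K_X$ and $D^2=4(9-k)$. If $k\le8$, every complex curve disjoint from $D$ is a $(-2)$-curve defined over $\mathbb R$, and it is real by (6). Also $T\cdot(T+K_X)=T^2<0$ for $T$ as in (a). If $k\ge9$, neither (a) nor (b) holds. So *$q$ is a universal denominator exactly when $k\le8$.* The same threshold appears in [2] for the different question of whether an odd power of $q$ is a sum of squares.

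Positivity of $D^2$ is not enough. Let a nonsingular cubic $c=0$ and a quartic $a=0$ meet transversally in twelve real points, and put $q=a^2+(1+x^2+y^2)c^2$. Then $D^2=16$. The strict transform $T$ of the cubic is disjoint from $D$ and satisfies $T\cdot(T+K_X)=0$. Hence $q$ is not a universal denominator.

### 10. Concluding remarks

The analytic and algebraic answers differ in one notable way. Theorem 3 allows curves of singular points, whereas Proposition 7 excludes them. The obstruction lies at the nonreal points of such a curve.

We have not treated reducible algebraic surfaces, and one irreducible case remains open. Suppose that all bounded polynomials on a surface $V$ are constant. If each space $\{g\colon g^2\le Cf\text{ on }V(\mathbb R)\text{ for some }C\}$, with $f\in\mathscr P^+(V)$, is finite-dimensional, then $\mathscr P^+(V)\ne\varSigma^2(V)$ by [20]. The examples of Mondal and Netzer [16] for semialgebraic sets show that this finiteness cannot be taken for granted. When it fails, we do not know whether the two cones can coincide. The proof of Theorem 14 shows that they cannot for complements of curves in the affine plane.

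## APPENDIX

**Theorem A** (Schmüdgen [24]). *If $W$ is an affine variety with $W(\mathbb R)$ compact, then every polynomial strictly positive on $W(\mathbb R)$ is a sum of squares in $\mathbb R[W]$.*

**Theorem B** (Lipman [14, Theorem 12.1]). *Let $X$ be proper over a noetherian local ring, with fibres of dimension at most one and $H^1(X,\mathcal O_X)=0$. An invertible sheaf on $X$ is trivial if it has degree zero on every curve of the closed fibre. It is globally generated if all these degrees are nonnegative.*

**Theorem C** (Zariski [27]). *If a complete linear system $|P|$ on a nonsingular projective surface has no fixed component, then $|nP|$ has no base points for some $n\ge1$.*

**Theorem D** (Witt [26]). *A smooth conic bundle over a nonsingular real curve has a section if every fibre over a real point has a real point.*

**Theorem E** (Artin [1]). *Let $\pi\colon X\to W$ be a resolution of a normal surface. Then $R^1\pi_*\mathcal O_X=0$ if and only if $T\cdot(T+K_X)<0$ for every nonzero effective exceptional divisor $T$ on $X_{\mathbb C}$.*
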